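\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\FD{\mathsf{FD}}
\def\DFD{\mathsf{DFD}}
\def\fit{\mathrm{fit}}
\def\dep{\mathrm{dep}}
\def\act{\mathrm{act}}
\def\lo{\mathrm{lo}}
\def\hi{\mathrm{hi}}
\def\far{\mathrm{far}}
\def\score{\mathrm{sc}}

\title{Searching Long Curves under the Fr\'echet Distance\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a near neighbor data structure for arbitrary polygonal chains under the Fr\'echet distance that has near-linear preprocessing time, near-linear query time, and a polylogarithmic approximation ratio. Fix $\eps>0$, and take any collection of chains in fixed dimension with $n$ vertices in total. After $O(n^{1+\eps})$ preprocessing time, we answer a query chain of $m\le n$ vertices in $O(mn^\eps)$ time with approximation ratio $(\log n)^{O(1/\eps)}$. The structure is deterministic. It works for the discrete distance and, when the spread is polynomial, for the continuous distance. Earlier published structures that avoid scanning the collection either have a ratio linear in the length of the chains or use space exponential in a power of that length.

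Our structure gives each chain $O(\log n)$ short labels, from which two chains can be tested for near equality without being read again. Within the same time and ratio bounds, we obtain a closest pair, a minimum spanning tree, and an oracle for all pairwise distances.
\end{abstract}

\section{Introduction}

The Fr\'echet distance compares two curves while respecting the order of their points, which makes it a standard tool for trajectories and time series. Such data usually comes as a large collection of curves, and the task is to find out which of them resemble one another.

Let $P$ and $Q$ be polygonal chains in $\R^d$ with vertices $p_1,\dots,p_m$ and $q_1,\dots,q_{m'}$. A \emph{matching} is a pair of continuous non-decreasing parameterizations of the two chains by $[0,1]$. Its cost is the largest distance between points with the same parameter. The \emph{(continuous) Fr\'echet distance} $\FD(P,Q)$ is the least cost of a matching. A \emph{coupling} is a sequence of index pairs leading from $(1,1)$ to $(m,m')$ in which each step increases one or both indices by one. Its cost is the largest distance between coupled vertices. The \emph{discrete Fr\'echet distance} $\DFD(P,Q)$ is the least cost of a coupling.

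Much is now known about a single pair of chains. Alt and Godau~\cite{AG} compute the distance in roughly quadratic time, and ratios below $3$ require essentially quadratic time under the Orthogonal Vectors Hypothesis~\cite{Bri,BOS}. Polynomial ratios in strongly subquadratic time were obtained for the discrete distance by Bringmann and Mulzer~\cite{BM} and Chan and Rahmati~\cite{CR}, and for the continuous distance by Colombe and Fox~\cite{CF}. Cheng, Huang, and Zhang~\cite{CHZ} reached a constant ratio, and van der Horst and Ophelders~\cite{HO} lowered it to $3+\eps$. Very recently, Huang, Wang, and Zhang~\cite{HWZ} obtained a constant ratio in $O(n^{1+\eps})$ time.

Much less is known about a collection of $N$ chains of $m$ vertices each. Even a linear time pairwise algorithm spends $Nm$ time on a nearest neighbor query and $N^2m$ time on a closest pair. For the discrete distance, Indyk~\cite{Ind02} achieves fast queries with ratio $O(\log m+\log\log N)$, using space exponential in $\sqrt m$. Driemel and Silvestri~\cite{DS} use near-linear space, with ratio $O(m)$. Ratio $1+\eps$ is available with space exponential in $m$~\cite{EP,FFK}. For the continuous distance on the line, one has a similar choice between a linear ratio and space exponential in the query length~\cite{DP,BDNP}. In higher dimensions, the structure of Cheng and Huang~\cite{CH} also uses exponential space. All of these structures are therefore suited to short chains.

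What is missing is a fingerprint for long curves. Strings can be preprocessed in linear time so that equality is tested in constant time. Colombe and Fox~\cite{CF} close their paper by pointing to the lack of such a test for near equality of subcurves. The pairwise algorithms found since then do not supply one.

\subsection*{Our results}

We construct fingerprints for any given family of chains, in time near-linear in their total size. We do not restrict the number of chains, their lengths, or their shapes.

\begin{theorem}\label{thm:main}
Fix $d$, and let $\mathrm{dist}$ be $\DFD$ or $\FD$. Let $\delta>0$, and let $\mathcal C$ be a set of chains in $\R^d$ with $n$ vertices in total. For $\FD$, assume that $\mathcal C$ lies in a box of side $n^{O(1)}\delta$. Let $c\sqrt{\log\log n/\log n}\le\eps\le1$, where $c$ is a sufficiently large constant.

In $O(n^{1+\eps})$ time, we can deterministically build a structure that gives any chain $Q$ with $m\le n$ vertices a set $L(Q)$ of $O(\log n)$ integer labels in $O(mn^\eps)$ time. For some $\alpha=(\log n)^{O(1/\eps)}$, the labels satisfy the following.
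\begin{enumerate}
\item If $P\in\mathcal C$ and $\mathrm{dist}(P,Q)\le\delta$, then $L(P)\cap L(Q)\neq\emptyset$.
\item If $L(Q)\cap L(Q')\ne\emptyset$, then $\mathrm{dist}(Q,Q')\le\alpha\delta$.
\end{enumerate}
\end{theorem}

Near neighbor search, distance oracles, and spanners follow directly (Corollaries~\ref{cor:ann} and~\ref{cor:all}). For the smallest permitted $\eps$, both $\alpha$ and $n^\eps$ are $2^{O(\sqrt{\log n\log\log n})}$.

We build $O(1/\eps)$ dictionaries of curve patterns. The patterns in each dictionary cover the input, and they reach $n^{\Theta(\eps)}$ times farther than those of the preceding dictionary. To make a new dictionary, we sort windows of the input with a decision tree. Each test in the tree is a function that changes by at most one between matched windows.

The difficulty is to find balanced tests quickly. We handle it by trying to describe all the windows at a tree node with a small common family of patterns. We lengthen these patterns by splicing two of them at a time. Two overlapping patterns can be spliced in very many ways, particularly where the curves are nearly periodic, so we choose the splice by binary search. Each step of the search either keeps a set of splices that serves half of the windows or exposes a balanced test. The errors made while building one dictionary only add up. They multiply only when we pass to the next dictionary.

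Two more ingredients are needed. Matched subcurves can have very different numbers of vertices, so we measure windows with a \emph{clock} that every cheap coupling nearly preserves. We also reduce the continuous distance to the discrete distance by a transformation applied to each chain separately.

Several ideas come from earlier work. The choice between a thin cut and a dense cluster is from Indyk's structure for $\ell_\infty$~\cite{Ind01}; see~\cite{ANNRW,KNT} for later versions. Naming longer pieces in terms of shorter ones goes back to Karp, Miller, and Rosenberg~\cite{KMR}. Andoni and Onak~\cite{AO} use a hierarchy with a polylogarithmic loss per level for edit distance. Our first dictionary snaps chains to shifted grids as in~\cite{DS,CR}. Our reachability summaries adapt those of Alt and Godau~\cite{AG}, which are also used in~\cite{HO,HWZ}.

Section~\ref{sec:prelim} introduces patterns and the clock. Section~\ref{sec:discrete} treats the discrete distance. Section~\ref{sec:cont} treats the continuous distance and derives the search structures. Section~\ref{sec:concl} discusses what remains open.

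\section{Preliminaries}\label{sec:prelim}

We use the real RAM with the floor function. We scale so that $\delta=1$ and measure distances in the $\ell_\infty$ norm, which costs a factor $\sqrt d$ in the Euclidean ratio. We assume $n$ is sufficiently large and write $\ell=\lceil\log_2n\rceil$.

Until Section~\ref{sec:cont}, a \emph{curve} is a sequence of at most $n$ points in $\R^D$. We identify a vertex with its index in its curve, and we write $m$ for the last index. A \emph{unit coupling} is a coupling of two curves with cost at most $1$. We use the usual composition property: couplings of $A$ with $B$ and of $B$ with $C$ yield a coupling of $A$ with $C$ in which each pair has a common partner in $B$.

\paragraph{Symbols and patterns.}
A \emph{symbol} $\sigma$ assigns a real number to each vertex of each curve so that $|\sigma(x)-\sigma(x')|\le1$ for every pair $(x,x')$ of every unit coupling. The value $\sigma(x)$ may depend on the whole curve containing $x$. A \emph{pattern} is a sequence $\Gamma=\sigma_1\cdots\sigma_k$ of symbols. Its \emph{cost} on an interval $[a,b]$ of vertices is the minimum, over couplings of $[1,k]$ with $[a,b]$, of the largest value $\sigma_i(x)$ at a coupled pair $(i,x)$.

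Given a unit coupling, the \emph{image} of $[a,b]$ is the interval $[a',b']$ of all vertices coupled to it. Both $(a,a')$ and $(b,b')$ are coupled pairs. By composition, the cost of a pattern on the image exceeds its cost on $[a,b]$ by at most $1$.

\paragraph{Summaries.}
Fix a pattern $\Gamma$, a threshold $g$, and an interval $I$ of a curve. For $a\in I$, let $E(a)$ be the set of $b\in I$ such that $\Gamma$ costs at most $g$ on $[a,b]$. The \emph{summary} of $\Gamma$ on $I$ consists of the set $V=\bigcup_aE(a)$ and three values for each $a$. The values $\lo(a)$ and $\hi(a)$ are the extreme elements of $E(a)$, if it has any. The value $\far(a)$ is the largest $b\in I$ such that some nonempty prefix of $\Gamma$ costs at most $g$ on $[a,b]$, or $a-1$ if there is none. By truncating a coupling, every $b\in[a,\far(a)]$ has such a prefix.

\begin{lemma}\label{lem:summary}
If $E(a)\neq\emptyset$, then $E(a)=V\cap[\lo(a),\hi(a)]$. Given summaries on $I$, each of the following takes $O(|I|\log n)$ time: computing $\bigcup_{a\in A}E(a)$ or $\bigcup_{a\in A}[a,\far(a)]$ for a set $A$; restricting a summary to a subinterval; and summarizing the concatenation of two patterns.
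\end{lemma}

\begin{proof}
Couplings are monotone paths in a planar grid with one diagonal per square. Let $b\in[\lo(a),\hi(a)]$ belong to $E(\bar a)$. If $\bar a\ge a$, the path from $\bar a$ to $b$ meets the path from $a$ to $\hi(a)$. Otherwise it meets the path from $a$ to $\lo(a)$. Switching paths shows that $b\in E(a)$.

The first two operations now reduce to scans. For the third, the end set of $a$ under $\Gamma\Gamma'$ is the union of $E'(y)\cup E'(y+1)$ over $y\in E(a)$, ignoring indices outside $I$. So the new $\lo$ and $\hi$ are range minima and maxima over $y\in V\cap[\lo(a),\hi(a)]$. The new $\far(a)$ is the maximum of the old value and the values $\far'(y),\far'(y+1)$ over the same range. The new set $V$ comes from the first operation.
\end{proof}

\paragraph{The clock.}
Let $\theta\le1/40$ be a parameter, and put $\eta=\theta/16$ and $C=\lceil2\ln n/\eta\rceil$. For $r=0,\dots,C$, cut a curve greedily from its start into maximal intervals of diameter at most $2r$. Call these the \emph{$r$-runs}, and let $k_r(x)$ be the number of them that end before vertex $x$. Choose weights $\beta_0,\dots,\beta_C$ with sum $1$ and $\beta_{r+1}=(1+\eta)\beta_r$, so that $\beta_0\le1/n$. The \emph{clock} of the curve is
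\[ w(x)=\sum_{r=0}^C\beta_rk_r(x). \]
It starts at $0$, never decreases, and grows by at most $1$ per vertex.

\begin{lemma}\label{lem:clock}
An interval $[x,y]$ meets at most $w(y)-w(x)+2$ of the $C$-runs. For any two pairs $(x,x')$ and $(y,y')$ of a unit coupling,
\[ \bigl|(w(y)-w(x))-(w(y')-w(x'))\bigr|\le\eta\,|w(y)-w(x)|+3. \]
\end{lemma}

\begin{proof}
By maximality, an interval of diameter at most $2r$ contains the first vertex of at most one $r$-run. The interval $[x,y]$ is covered by $k_r(y)-k_r(x)+1$ of the $r$-runs. Hence $k_C(y)-k_C(x)\le k_r(y)-k_r(x)+1$ for all $r$. Averaging gives the first claim.

For the second, we may assume $x\le y$ and $x'\le y'$. The images of the covering $r$-runs have diameter at most $2r+2$ and cover $[x',y']$. Hence
\[ k_{r+1}(y')-k_{r+1}(x')\le k_r(y)-k_r(x)+1. \]
Multiply by $\beta_{r+1}$ and sum over $r<C$. The omitted term for $k_0$ contributes at most $\beta_0n\le1$, so
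\[ w(y')-w(x')\le(1+\eta)(w(y)-w(x))+3. \]
The same holds with the curves exchanged, and the two inequalities give the claim.
\end{proof}

\paragraph{Sites and spans.}
A \emph{scale} is a number $s\ge8/\theta$. Group the vertices of a curve by the value of $\lfloor8w(x)/(\theta s)\rfloor$. The first vertex of a group is the \emph{$s$-site} of every vertex in that group. A unit coupling \emph{links} two $s$-sites if it couples a vertex of one group to a vertex of the other. It links every site of either curve to some site of the other. An integer function on the $s$-sites of all curves is \emph{stable} if it differs by at most $1$ on linked sites.

Suppose a unit coupling links $s$-sites $z,z'$ and contains a pair $(x,x')$ with $|w(x)-w(z)|\le3.5s$. Lemma~\ref{lem:clock} gives
\begin{equation}\label{eq:offset}
\bigl|(w(x)-w(z))-(w(x')-w(z'))\bigr|\le2\cdot\tfrac18\theta s+4\eta s+3\le\tfrac78\theta s.
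\end{equation}

For $0\le\kappa<1$, an interval $[a,b]$ is an \emph{$(s,\kappa)$-span} about a vertex $x$ if
\begin{itemize}
\item $w(x)-w(a)$ and $w(b)-w(x)$ are both at most $(2+\kappa)s$;
\item $a=1$ or $w(x)-w(a)\ge(1-\kappa)s$; and
\item $b=m$ or $w(b)-w(x)\ge(1-\kappa)s$.
\end{itemize}
Such an interval contains $x$. By~\eqref{eq:offset}, the image of an $(s,\kappa)$-span about an $s$-site is an $(s,\kappa+\theta)$-span about any site linked to it by the same coupling.

A \emph{splice} of patterns $\Gamma_1$ and $\Gamma_2$ is a pattern $\Gamma_1[1..t]\,\Gamma_2$ with $0\le t\le|\Gamma_1|$.

\begin{lemma}\label{lem:splice}
Every vertex $x$ has $s$-sites $x_1,x_2$ within clock distance $s$ with the following property. If $\Gamma_i$ costs at most $g$ on an $(s,0.15)$-span about $x_i$ for $i=1,2$, then some splice of $\Gamma_1$ and $\Gamma_2$ costs at most $g$ on a $(1.5s,0)$-span about $x$.
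\end{lemma}

\begin{proof}
Let $y_1$ and $y_2$ be the first and last vertices within clock distance $0.75s$ of $x$, and let $x_i$ be the site of $y_i$. Note that $1+\theta s/8\le0.01s$. Write $[a_i,b_i]$ for the given spans. Since $|w(x_i)-w(x)|\le0.76s$, both spans contain $x$ and lie within clock distance $3s$ of it.

If $y_1=1$, then $a_1=1$. Otherwise $w(x_1)\le w(x)-0.74s$. In both cases, $a_1=1$ or $w(a_1)\le w(x)-1.5s$. Likewise, $b_2=m$ or $w(b_2)\ge w(x)+1.5s$.

If $a_2\le a_1$, use $\Gamma_2$ on $[a_2,b_2]$. Otherwise $a_2\in[a_1,b_1]$ is coupled to some position $t$ of $\Gamma_1$, and we use $\Gamma_1[1..t]\,\Gamma_2$ on $[a_1,b_2]$.
\end{proof}

\section{Labeling Point Sequences}\label{sec:discrete}

In this section, $\mathcal C$ is a set of curves with at most $n$ vertices in total. Choose an integer $J$ with $\sqrt\ell\le J\le\ell$, and set
\[ K=1.5^J,\qquad H=\lceil\log_Kn\rceil,\qquad\zeta=\frac1{2J+2},\qquad\Delta=\ell/\zeta,\qquad\rho=84(J+2)\ell\Delta. \]
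For $h=0,\dots,H$, set
\[ G_h=2\rho^{H-h},\qquad\theta=\frac1{20G_0},\qquad S_h=\frac{8K^h}{\theta}. \]
We have $\rho=O(\log^4n)$, so $G_0=(\log n)^{O(H)}=n^{o(1)}$. Finally, put
\[ q=3DS_0+1,\qquad\alpha=q(2C+2G_0+1)=O(DG_0^2\log n). \]
The notation $O^*$ hides a fixed polynomial in $K$, $G_0$, $D$, and $\log n$.

A \emph{level-$h$ dictionary} is a list of at most $n$ patterns, called \emph{letters}. Each has length at most $3S_02^{Jh}$, which is less than $n^3$. We require three properties.
\begin{description}
\item[Coverage.] About every vertex of every curve in $\mathcal C$, there is an $(S_h,0.1)$-span on which some letter costs at most $0$.
\item[Accuracy.] Each symbol $\sigma$ of a letter has a cube of side $\alpha$ that contains every vertex $x$ with $\sigma(x)<G_h$.
\item[Sparsity.] Each vertex $x$ of each curve has a \emph{list} of $O^*(1)$ letters. The list includes every letter that costs less than $G_h$ on an interval containing $x$.
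\end{description}
Accuracy and sparsity apply to all curves, including future queries. We first construct the dictionaries and then bound the running time.

\subsection{The first dictionary}

Take $q$ grids of open cubes of side $\alpha$, where the $i$th grid is shifted by $i(2C+2G_0+1)$ in every coordinate. A cube defines the symbol whose value at $x$ is $G_0$ minus the distance from $x$ to the complement of the cube. These symbols satisfy accuracy.

For each input vertex $x$, take the shortest $(S_0,0)$-span about $x$. Its clock length is at most $2S_0+2$, so it meets at most $3S_0$ of the $C$-runs. For one run and one coordinate, at most one grid has a hyperplane orthogonal to that coordinate within distance $G_0$ of the run's bounding box. Some grid therefore has no hyperplane that close to any of these runs.

List the cubes of this grid visited by the span, omit consecutive repetitions, and make the resulting pattern a letter. It has length at most $3S_0$ and costs at most $0$ on the span. After discarding duplicate letters, we have coverage.

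The cubes of one grid are disjoint. So if a letter costs less than $G_0$ on an interval, it equals the sequence of cubes visited by that interval, with consecutive repetitions omitted. At most $q(3S_0)^2$ such sequences of length at most $3S_0$ pass through a given vertex. Looking them up in the sorted dictionary gives the vertex's list.

\subsection{Splitting a set of sites}\label{sec:split}

Suppose we have a level-$h$ dictionary with $h<H$. Write $G=G_h$, $p=G_{h+1}$, and $S=S_{h+1}$. Let $Z$ be a nonempty set of $S$-sites of curves in $\mathcal C$.

A \emph{test} is a pair $(f,t)$, where $f$ is a stable function on $S$-sites and $t$ is an integer. It divides $Z$ into an \emph{inner} part with $f\le t-p$, an \emph{outer} part with $f>t+p$, and the remaining \emph{boundary}. The test is \emph{thin} if its boundary has at most $|Z|/(2\Delta)$ sites. The next lemma is the core of the construction.

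\begin{lemma}\label{lem:split}
There is a thin test $(f,t)$ of one of the following two kinds.
\begin{description}
\item[Balanced.] The inner and outer parts each have at most $(1-\zeta)|Z|$ sites.
\item[Naming.] The inner part has at least $|Z|/2$ sites. The test comes with a pattern $\Gamma$, a concatenation of at most $2^J$ substrings of letters, that costs at most $G-p$ on some $(S,0.05)$-span about each inner site.
\end{description}
\end{lemma}

Put $T=4\Delta p$ and $U=7\ell T$, so that $G=(3J+6)U$. For any stable $f$ and integer $\tau$, the range $(\tau,\tau+T]$ consists of $2\Delta$ bands of width $2p$. The band holding the fewest sites of $Z$ is the boundary of a thin test. We call it the \emph{thin test for $f$ above $\tau$}.

We repeatedly use the following binary search.

\begin{lemma}\label{lem:narrow}
Let $\mathcal P$ be a list of at most $n^6$ patterns, each with a stable function $f_\Gamma$. For a sublist $\mathcal P'$, write $f_{\mathcal P'}=\min_{\Gamma\in\mathcal P'}f_\Gamma$. Suppose $f_{\mathcal P}\le0$ on at least $\zeta|Z|$ sites of $Z$. By evaluating $f_{\mathcal P'}$ on $Z$ for $O(\ell)$ contiguous sublists, we find either a thin balanced test or a pattern $\Gamma\in\mathcal P$ with $f_\Gamma\le U$ on at least half of $Z$.
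\end{lemma}

\begin{proof}
A minimum of stable functions is stable. We maintain a contiguous sublist $\mathcal P'$ and an integer $\tau$ such that $f_{\mathcal P'}\le\tau$ on at least $\zeta|Z|$ sites. Initially $\mathcal P'=\mathcal P$ and $\tau=0$.

If $f_{\mathcal P'}\le\tau+T$ on fewer than half of the sites, then the thin test for $f_{\mathcal P'}$ above $\tau$ is balanced, and we stop. Otherwise, we increase $\tau$ by $T$. If $\mathcal P'$ has a single pattern, we return it. If not, one half of $\mathcal P'$ has value at most $\tau$ on at least $|Z|/4\ge\zeta|Z|$ sites, and we continue with that half. There are at most $6\ell+1\le7\ell$ rounds.
\end{proof}

We now describe the procedure behind Lemma~\ref{lem:split}. It has stages $j=0,\dots,J$. Stage $j$ builds a family $\mathcal F_j$ of patterns at scale $s_j=1.5^jS_h$ and threshold $g_j=3(j+1)U$. Thus $s_J=S$. We also put $g_{-1}=0$, $\kappa_0=0.1$, and $\kappa_j=0$ for $j\ge1$.

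For an $s_j$-site $x$, let $\fit_j(\Gamma,x)$ be the least $g\in\{0,\dots,G-1\}$ such that $\Gamma$ costs at most $g$ on some $(s_j,\kappa_j+g\theta)$-span about $x$. If there is no such $g$, let it be $G$. Note that $G\theta\le0.05$. Taking images increases costs by at most $1$ and the span parameter by at most $\theta$, so $\fit_j(\Gamma,\cdot)$ is stable. The same is true of
\[ \phi_j(x)=\min_{\Gamma\in\mathcal F_j}\fit_j(\Gamma,x), \]
which we take to be $G$ while $\mathcal F_j$ is empty.

A site $z\in Z$ is \emph{$j$-good} if $\phi_j(x)\le g_j$ for every $s_j$-site $x$ within clock distance $2(S-s_j)$ of $z$. Every site of $Z$ is $(-1)$-good.

The candidate list $\mathcal P_0$ is the level-$h$ dictionary. For $j\ge1$, the list $\mathcal P_j$ consists of all splices $\Gamma_1[1..t]\,\Gamma_2$ with $\Gamma_1,\Gamma_2\in\mathcal F_{j-1}$, ordered lexicographically by $(\Gamma_1,\Gamma_2,t)$. We never write this list out.

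A candidate is useful for $z$ if it fits somewhere near $z$ where the current family does not. To measure this, let $f_\Gamma(z)$ be the least integer $v\ge0$ for which some $s_j$-site $x$ on the curve of $z$ satisfies
\begin{equation}\label{eq:gain}
|w(x)-w(z)|\le(2+v\theta)S,\qquad\fit_j(\Gamma,x)\le g_{j-1}+v,\qquad\phi_j(x)\ge g_j-v.
\end{equation}
The value $v=G$ always qualifies.

Stage $j$ starts with $\mathcal F_j=\emptyset$. While at least $\zeta|Z|$ sites are $(j-1)$-good but not $j$-good, we apply Lemma~\ref{lem:narrow} to $\mathcal P_j$ and the functions $f_\Gamma$. If it returns a test, the whole procedure returns that test. If it returns a pattern, we add the pattern to $\mathcal F_j$, which changes $\phi_j$ and the functions $f_\Gamma$.

If all stages finish, we apply Lemma~\ref{lem:narrow} once more, to the list $\mathcal F_J$ and the functions $\fit_J(\Gamma,\cdot)-g_J$. If it returns a test, we return that test. If it returns a pattern $\Gamma$, we return the thin test for $\fit_J(\Gamma,\cdot)-g_J$ above $U$, as a naming test.

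\begin{lemma}\label{lem:stages}
Every call to Lemma~\ref{lem:narrow} meets its hypotheses, and $|\mathcal F_j|\le100K/\theta$ for all $j$.
\end{lemma}

\begin{proof}
We first show that $f_\Gamma$ is stable. Suppose a unit coupling links $z$ and $z'$, and $x$ satisfies~\eqref{eq:gain} for $z$ with $v\le G$. Let $x'$ be the $s_j$-site of a vertex coupled to $x$. By~\eqref{eq:offset},
\[ |w(x')-w(z')|\le|w(x)-w(z)|+\tfrac78\theta S+\tfrac18\theta s_j\le(2+(v+1)\theta)S. \]
The sites $x$ and $x'$ are linked, and $\fit_j(\Gamma,\cdot)$ and $\phi_j$ are stable. Hence $x'$ satisfies~\eqref{eq:gain} for $z'$ with $v+1$.

Next, let $z$ be $(j-1)$-good but not $j$-good. Some $s_j$-site $x$ within clock distance $2(S-s_j)$ of $z$ has $\phi_j(x)>g_j$. If $j=0$, coverage gives a letter $\Gamma$ with $\fit_0(\Gamma,x)=0$. If $j\ge1$, take the two sites given by Lemma~\ref{lem:splice} for $x$ at scale $s_{j-1}$. Their clock distance from $z$ is at most
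\[ 2(S-s_j)+s_{j-1}=2(S-s_{j-1}). \]
So both have $\phi_{j-1}\le g_{j-1}<G$, and that lemma gives a splice $\Gamma\in\mathcal P_j$ with $\fit_j(\Gamma,x)\le g_{j-1}$. In either case, $f_\Gamma(z)=0$.

Now suppose we add $\Gamma$ to $\mathcal F_j$. For at least half of the sites $z\in Z$, some $x$ satisfies~\eqref{eq:gain} with $v=U$. Before the addition, $\phi_j(x)\ge g_j-U=g_{j-1}+2U$. From then on, $\phi_j(x)\le g_{j-1}+U$. Thus each pair $(z,x)$ plays this role at most once. There are at most $48K/\theta+2\le50K/\theta$ sites at scale $s_j$ within clock distance $3S$ of a given $z$. Therefore $|\mathcal F_j|\le100K/\theta\le n$. Patterns have length less than $n^3$, so the next candidate list has at most $n^6$ entries.

Finally, if all stages finish, at least $(1-(J+1)\zeta)|Z|=|Z|/2$ sites $z$ are $J$-good. Each has $\phi_J(z)\le g_J$, which justifies the last call.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
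By Lemma~\ref{lem:stages}, the procedure terminates. Tests returned by Lemma~\ref{lem:narrow} are thin and balanced, so it remains to check the naming test. Its inner part contains all sites with $\fit_J(\Gamma,z)\le g_J+U$, and these are at least half of $Z$. Every inner site has
\[ \fit_J(\Gamma,z)\le g_J+U+T\le G-p. \]
This gives the required span. By induction on $j$, every pattern in $\mathcal F_j$ is a concatenation of at most $2^j$ substrings of letters.
\end{proof}

\subsection{The next dictionary}

We build a decision tree on the $S$-sites of $\mathcal C$. At a node holding a nonempty set $Z$, we apply Lemma~\ref{lem:split}, set the boundary aside, and pass the inner and outer parts to two children. The inner child of a naming test is a \emph{named leaf}. A child with no sites is an unnamed leaf. We recurse on all other children.

Each recursive step shrinks the set by a factor of at most $1-\zeta$, so a path contains at most $\Delta$ tests. Since the tests are thin, at most half of the sites are set aside in total. We build another tree for those sites, and continue in this way. After at most $\ell+1$ trees, every $S$-site of $\mathcal C$ has been placed in a named leaf.

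Any $S$-site $z$ of any curve can be routed through a tree. At a test $(f,t)$, it moves to the inner child with \emph{margin} $t+1-f(z)$ if $f(z)\le t$. Otherwise it moves to the outer child with margin $f(z)-t$. For a named leaf $\lambda$, let $\dep_\lambda(z)$ be the least margin along the route if $z$ reaches $\lambda$, and $0$ otherwise.

If $\dep_\lambda(z)\ge2$, then every site linked to $z$ follows the same route with margins smaller by at most $1$. Hence $\dep_\lambda$ is stable. The sites placed in $\lambda$ during construction have $\dep_\lambda\ge p$.

For a vertex $x$, define
\[ \act_\lambda(x)=\min_z\ \max\Bigl\{p-\dep_\lambda(z),\ \frac{|w(x)-w(z)|-3S}{\theta S}\Bigr\}, \]
where $z$ ranges over the $S$-sites of its curve. The \emph{letter of $\lambda$} is obtained from the pattern of its naming test by replacing each symbol $\sigma$ with
\begin{equation}\label{eq:newsymbol}
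\max\{\sigma-(G-p),\ \act_\lambda\}.
\end{equation}

\begin{lemma}\label{lem:next}
The letters of the named leaves form a level-$(h+1)$ dictionary. At level $H$, each list has at most $\ell+1$ letters.
\end{lemma}

\begin{proof}
We first check that $\act_\lambda$ is a symbol. Using the site of $x$ shows that $\act_\lambda(x)\le p$. So a minimizing site $z$ lies within clock distance $3.05S$ of $x$. Given a unit coupling containing $(x,x')$, let $z'$ be a site it links to $z$. By stability and~\eqref{eq:offset}, neither term of the maximum grows by more than $1$ when $(x,z)$ is replaced by $(x',z')$. Thus $\act_\lambda$ and the functions~\eqref{eq:newsymbol} are symbols.

Different named leaves hold disjoint nonempty sets of input sites, so there are at most $n$ letters. The length bound follows from Lemma~\ref{lem:split}. If~\eqref{eq:newsymbol} is less than $p$, then $\sigma<G$, so accuracy is inherited.

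For coverage, let $z$ be the site of an input vertex $x$, and let $\lambda$ be the leaf where $z$ was placed. The pattern of the naming test costs at most $G-p$ on an $(S,0.05)$-span about $z$. We have $\act_\lambda\le0$ throughout this span, so the new letter costs at most $0$ there. The span is also an $(S,0.1)$-span about $x$.

For sparsity, let the list of $x$ contain the letters with $\act_\lambda(x)<p$. Each such leaf is reached by one of the $O(1/\theta)$ sites within clock distance $4S$ of $x$, and each site reaches one leaf per tree. At level $H$ we have $\theta S_H/8\ge n$, so every curve has exactly one site.
\end{proof}

\subsection{Running time}

\begin{lemma}\label{lem:time}
All dictionaries can be built in $O^*(1)$ time per input vertex. Afterward, any curve can be prepared in $O^*(1)$ time per vertex. Preparation gives its lists at every level, and lets us summarize any substring of a level-$h$ letter on an interval $I$, at any integer threshold $0\le g<G_h$, in $O^*(|I|)$ time.
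\end{lemma}

\begin{proof}
We proceed level by level. Let $A_h|I|$ bound the time for a summary request at level $h$. At level $0$, we compose the summaries of at most $3S_0$ individual symbols, so $A_0=O^*(1)$. The clock and the level-$0$ lists also take $O^*(1)$ time per vertex.

\emph{Evaluating tests.} Suppose a curve is prepared through level $h$. Consider one of the functions of Section~\ref{sec:split} at an $S$-site $z$. Its value is determined by fits at $O(K/\theta)$ sites $x$. All spans involved lie in the interval $I_z$ of vertices within clock distance $5S$ of $z$. We treat each $x$ and each threshold $g<G$ separately. The span conditions then prescribe one interval of allowed first vertices and one interval of allowed last vertices.

For a pattern in a family $\mathcal F_j$, we compose the summaries of its at most $2^J\le K^2$ pieces. We then test whether an allowed first vertex reaches an allowed last vertex. For a sublist of $\mathcal P_0$, we do the same for those of its letters that appear in the list of $x$. By sparsity, no other letter matters.

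For $j\ge1$, a contiguous sublist of $\mathcal P_j$ is a union of at most $|\mathcal F_{j-1}|^2$ sets of the form
\[ \{\Gamma_1[1..t]\,\Gamma_2:t_1\le t\le t_2\}. \]
We handle $t=0$ separately, so assume $t_1\ge1$. We propagate the allowed first vertices through $\Gamma_1[1..t_1-1]$, if that pattern is nonempty. The $\far$ values of $\Gamma_1[t_1..t_2]$ then give all vertices at which any of the permitted prefixes can end. We propagate these through $\Gamma_2$. At each junction, a last vertex $y$ permits $y$ or $y+1$ as the next first vertex. By Lemma~\ref{lem:summary}, this handles all values of $t$ with three summaries.

One evaluation therefore takes $O^*(A_h|I_z|)$ time. During construction, a site visits at most $(\ell+1)\Delta$ nodes. By Lemma~\ref{lem:stages}, it undergoes $O^*(1)$ evaluations at each. Routing a site takes one evaluation per node visited. Each vertex lies in $O(1/\theta)$ of the intervals $I_z$. Building the trees, routing all sites, and computing the values $\act_\lambda(x)<p$ thus take $O^*(A_h)$ time per vertex. A test is stored in $O^*(1)$ space, as an index range together with the families in force when it was found.

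\emph{Summarizing new letters.} The letter of $\lambda$ has at most $K^2$ pieces, each a substring of a level-$h$ letter modified by~\eqref{eq:newsymbol}. To summarize all or part of one piece at threshold $g<p$, we find the maximal intervals on which $\act_\lambda\le g$. On each of them, we make a level-$h$ request at threshold $g+G-p<G$.

During preparation, we compute and store these summaries for every whole piece and every $g<p$. Only vertices whose lists contain the letter take part, so this costs $O^*(A_h)$ time per vertex.

A requested substring consists of whole pieces and at most two partial pieces. We restrict the stored summaries of the former to $I$, compute the latter on $I$ as just described, and compose the results. Hence
\[ A_{h+1}\le2A_h+O(K^2\log n). \]
Since $2^H\le G_0$, we have $A_h=O^*(1)$ with the same polynomial for all $h$. Summing over the $H$ levels finishes the proof.
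\end{proof}

We can now label point sequences.

\begin{lemma}\label{lem:discrete}
Let $D=(\log n)^{O(1)}$, and let $\eps$ be as in Theorem~\ref{thm:main}. For sequences in $\R^D$ under $\DFD$, there are label sets with the properties stated in that theorem. Construction and labeling each take $O(n^\eps)$ time per vertex.
\end{lemma}

\begin{proof}
Let $L(Q)$ be the set of indices of the level-$H$ letters that cost at most $1$ on the whole of $Q$. Since $G_H=2$, all of them appear in the list of the first vertex. So there are at most $\ell+1$, and their summaries identify them.

At scale $S_H$, every span is an entire curve. By coverage, each $P\in\mathcal C$ has a letter of cost at most $0$ on all of $P$. If $\DFD(P,Q)\le1$, this letter belongs to both $L(P)$ and $L(Q)$.

If two curves share a label, then by accuracy both are within discrete distance $\alpha/2$ of the same sequence of cube centers. Their distance is at most $\alpha$.

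Take $J=\lceil c'\eps\ell\rceil$ for a small constant $c'>0$. Then $H=O(1/\eps)$, so $G_0$ and $\alpha$ are $(\log n)^{O(1/\eps)}$. The time per vertex in Lemma~\ref{lem:time} is at most $n^{\eps/2}(\log n)^{O(1/\eps)}$. This is $O(n^\eps)$ when the constant $c$ in the lower bound on $\eps$ is large enough.
\end{proof}

\section{Continuous Chains and the Search Structures}\label{sec:cont}

Subdividing every edge into unit steps would reduce the continuous distance to the discrete distance, but could create polynomially many points per edge. Instead, we describe each point of a chain by the longest canonical segments that the chain follows there. This description changes slowly in the interior of a long edge, so few samples suffice.

Fix $d$, let all chains lie in $[0,\Phi]^d$ with $2\le\Phi\le n^{O(1)}$, and put $\Lambda=\lceil\log_2\Phi\rceil$.

\begin{lemma}\label{lem:reduction}
Let $R\le n$ be a positive integer. We can map each chain $P$ with $m$ vertices to a sequence $F(P)$ of $O(mR\Lambda)$ points in dimension $O(\log^2n)$, in time $m(R\log n)^{O(1)}$, so that:
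\begin{enumerate}
\item if $\FD(P,Q)\le1$, then $\DFD(F(P),F(Q))\le6$; and
\item if $\DFD(F(P),F(Q))<R/(\Lambda+1)$, then $\FD(P,Q)\le44R$.
\end{enumerate}
\end{lemma}

\paragraph{Rails.}
A \emph{rail} has a rank $j\in\{0,\dots,\Lambda\}$ and a \emph{unit} $b=2^jR$. A rail of rank $0$ is a point of $R\mathbb Z^d$. A rail of positive rank is a directed segment with endpoints in $R\mathbb Z^d$, together with an axis $k$. Its $k$th coordinate runs between $(a-100)b$ and $(a+100)b$ for some integer $a$, and no other coordinate changes by more than $400b$.

Regard a chain $P$ as a function of time. For a rail $r$ of positive rank, let $e_r(\tau)$ be the least integer $g$ such that some subcurve containing time $\tau$ is within Fr\'echet distance $g$ of $r$. We call such a subcurve a \emph{witness}. The \emph{score} $\score_r(\tau)$ is the following quantity, truncated to the range $[0,R]$:
\[
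\begin{cases}
2R-\|P(\tau)-r\|&\text{for rank }0,\\
\min\bigl\{2R-e_r(\tau),\ R\,(2-|P_k(\tau)-ab|/b)\bigr\}&\text{for positive rank.}
\end{cases}
\]
A rail is \emph{active} at $\tau$ if its score is positive.

Suppose a rail of positive rank is active at $\tau$. The rail point matched to $P(\tau)$ has $k$th coordinate within $3b$ of $ab$. So it lies within $6b$ of the rail's midpoint, and $P(\tau)$ lies within $7b$ of the midpoint. The ends of a witness are at least $99b$ from the midpoint. Consequently:
\begin{itemize}
\item[($*$)] Every time interval that contains $\tau$, and on which $P$ stays within $98b$ of the midpoint, lies inside the witness.
\end{itemize}
In particular, moving a distance $u\le b$ along an edge cannot increase $e_r$ if we start where $r$ is active. So such a move changes the score by at most $Ru/b$. This bound also holds at rank $0$.

Let $M_j(\tau)$ be the largest score of a rail of rank at least $j$, and let $M_{\Lambda+1}=0$. The \emph{weight} of a rail $r$ of rank $j$ is
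\[ \psi_r(\tau)=\max\{0,\ \score_r(\tau)-M_{j+1}(\tau)\}. \]
The nearest grid point shows that $M_0=R$. Some difference $M_j-M_{j+1}$ is therefore at least $R/(\Lambda+1)$, and so is the weight of some rail.

\paragraph{Samples.}
Let $j(\tau)$ be the largest $j\ge1$ such that $P(\tau)$ is at least $101\cdot2^jR$ from both ends of its edge, or $0$ if there is none. Some rail of rank $j(\tau)$ has score $R$. To find it when $j(\tau)\ge1$, take the dominant axis $k$ of the edge and the integer $a$ nearest to $P_k(\tau)/b$, and round the corresponding part of the edge to the grid. It follows that all rails of rank less than $j(\tau)$ have weight $0$.

Choose sample times, including all vertices, so that consecutive samples $\tau,\tau^+$ are at distance at most $2^{\min\{j(\tau),j(\tau^+)\}}$. This takes $O(R)$ samples per rank on each edge. Between two consecutive samples, rails of rank below that minimum have weight $0$, and all other scores vary by at most $1$. Hence every weight varies by at most $2$.

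\paragraph{Coordinates.}
The \emph{color} of a rail records its rank and, modulo $21$, the coordinates of its endpoints divided by $R$. For positive rank, it also records the axis, the direction along that axis, and $a\bmod4$. There are $O(\Lambda)$ colors.

At any time $\tau$, at most one rail of each color is active. This is immediate at rank $0$. Two active rails of the same color and positive rank have the same $a$; say they run in the increasing direction. Both witnesses contain the first time after $\tau$ at which $P_k=(a+100)b-2R$. At that time $P$ is within $10R$ of both terminal endpoints. These endpoints differ by at most $20R$, so they are equal. The same argument applies to the initial endpoints.

Encode the endpoints of a rail that can be active in $O(\log n)$ bits. We use one coordinate for each color, bit position, and bit value. Its value at time $\tau$ is the largest weight of a rail that has that color and that value in that position. The sequence $F(P)$ lists these vectors at the sample times.

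\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
\emph{Computation.} Rank $0$ is immediate. Fix a positive rank, an axis, a direction, and an integer $a$. A \emph{crossing} is a minimal time interval in which $P$ traverses the slab $|x_k-ab|\le100b-2R$ in that direction. A rail with these parameters can be active only during a crossing, and its endpoints are within $10R$ of the crossing's endpoints. So each crossing has $O(1)$ candidate rails.

A witness stays in the slab $|x_k-ab|\le101b$ and never moves backward by more than $4R$ along the axis. Extend a crossing in both directions until the chain ends, leaves this wider slab, or reaches another crossing. The extension contains the witnesses for the crossing. Conversely, every subcurve of the extension at distance less than $2R$ from a candidate rail contains the crossing.

We can thus find $e_r$, when it is below $2R$, with $2R$ partial matching tests between the extension and a segment. Each takes linear time~\cite{AG}. We process only crossings that contain a sample. For each rank, a sample or vertex lies in $O(1)$ extensions, which gives the time bound.

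\emph{First claim.} Under a matching of cost at most $1$, the scores of a rail at matched times differ by at most $1$. Weights, and hence vectors, differ by at most $2$. Rounding both times down to samples gives a coupling of cost at most $6$.

\emph{Second claim.} Let $(\tau_i,\tau_i')$ be the pairs of sample times in a coupling of cost less than $R/(\Lambda+1)$. Choose a rail $r_i$, with unit $b_i$, whose weight on $P$ at $\tau_i$ is at least $R/(\Lambda+1)$. All the coordinates that encode $r_i$ are positive for $Q$ at $\tau_i'$. Only one rail of that color is active there, so $r_i$ also has positive weight on $Q$.

If $r_i$ has rank $0$, put $\mu_i=\tau_i'$. Otherwise, let $\mu_i$ be a time in the witness on $Q$ that is matched to the same rail point as $P(\tau_i)$. In both cases,
\[ \|P(\tau_i)-Q(\mu_i)\|\le4R. \]
Let $I_i$ be the time interval between $\tau_i'$ and $\mu_i$. Both $P(\tau_i)$ and all of $Q(I_i)$ lie within $7b_i$ of the midpoint of $r_i$.

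The times $\mu_i$ need not be increasing. We claim that if $i<i'$ and $\mu_{i'}<\mu_i$, then $\|Q(\mu_i)-Q(\mu_{i'})\|\le36R$. Let $r$ be a rail of largest rank among $r_i,\dots,r_{i'}$, and let $b$ be its unit. Its rank is positive, since otherwise $\mu_i=\tau'_i\le\tau'_{i'}=\mu_{i'}$.

The intervals $I_i$ and $I_{i'}$ intersect, so their union contains $\tau'_i,\dots,\tau'_{i'}$. On this union, $Q$ has diameter at most $28b$ and stays within $35b$ of the midpoint of $r$. The points $P(\tau_i),\dots,P(\tau_{i'})$, and the segments between them, are then within $49b$ of that midpoint. By~($*$), both portions lie inside witnesses for $r$.

Say $r$ increases along axis $k$. Then $P_k(\tau_{i'})\ge P_k(\tau_i)-4R$, and so $Q_k(\mu_{i'})\ge Q_k(\mu_i)-12R$. The rail points matched to $Q(\mu_{i'})$ and $Q(\mu_i)$ appear in that order. They therefore differ by at most $16R$ along axis $k$, and by at most $32R$ in norm. The claim follows.

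Put $\mu_i^*=\max_{l\le i}\mu_l$. By the claim, $\|P(\tau_i)-Q(\mu_i^*)\|\le40R$. Only rails of rank $0$ are active at the ends of a chain, so the times $\mu_i^*$ run monotonically from the start of $Q$ to its end.

It remains to match the pieces in between. If $\mu_i^*<\mu_{i+1}^*$, then
\[ [\mu_i^*,\mu_{i+1}^*]\subseteq[\mu_i,\mu_{i+1}]\subseteq I_i\cup[\tau_i',\tau_{i+1}']\cup I_{i+1}. \]
If $r_i$ and $r_{i+1}$ both have rank $0$, this piece of $Q$ is a segment. Otherwise let $b=\max\{b_i,b_{i+1}\}$. Since $r_i$ has positive weight at $\tau_i'$, its rank is at least $j(\tau_i')$, so the step from $\tau'_i$ to $\tau'_{i+1}$ has length at most $b$. On the displayed union, $Q$ thus has diameter at most $29b$. By~($*$), the piece lies in the witness of the larger rail. It is within Fr\'echet distance $2R$ of a segment, and so within $4R$ of its own chord.

In every case, $P[\tau_i,\tau_{i+1}]$ is a segment within Fr\'echet distance $40R$ of that chord. Concatenating these matchings gives $\FD(P,Q)\le44R$.
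\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The discrete case is Lemma~\ref{lem:discrete} with $D=d$.

For the continuous case, enlarge the bounding box of $\mathcal C$ by $1$. A query that leaves this box has no neighbor and receives no labels. Let $\alpha_0=(\log n)^{O(1/\eps)}$ be the ratio of Lemma~\ref{lem:discrete} for size bound $n^2$, parameter $\eps/4$, and the dimension in Lemma~\ref{lem:reduction}. Set $R=\lceil6\alpha_0\rceil(\Lambda+1)+1$.

The sequences $F(P)$ for $P\in\mathcal C$ have $O(nR\Lambda)\le n^2$ points in total. We build the discrete structure for them with threshold $6$, and give a chain $Q$ the labels of $F(Q)$. Lemma~\ref{lem:reduction} yields both properties with ratio $O(R)$. The time per original vertex is $n^{\eps/2}(R\log n)^{O(1)}=O(n^\eps)$.
\end{proof}

Storing one input chain under each label gives our near neighbor structure.

\begin{corollary}\label{cor:ann}
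Under the hypotheses of Theorem~\ref{thm:main}, we can preprocess $\mathcal C$ in $O(n^{1+\eps})$ time and answer a query $Q$ with $m\le n$ vertices in $O(mn^\eps)$ time. If some input chain is within distance $\delta$ of $Q$, we return one within distance $(\log n)^{O(1/\eps)}\delta$.
\end{corollary}

\begin{corollary}\label{cor:all}
Let $\mathcal C$ consist of $N$ chains in fixed dimension with $n$ vertices in total, whose coordinates are integers of size $n^{O(1)}$. Let $\eps$ be as in Theorem~\ref{thm:main}. For either distance, we can compute the following in $O(n^{1+\eps})$ time, each with ratio $(\log n)^{O(1/\eps)}$:
\begin{enumerate}
\item an oracle that estimates the distance between any two input chains in $O(\log^2n)$ time;
\item a spanner with $O(N\log^2n)$ edges; and
\item a closest pair and a minimum spanning tree.
\end{enumerate}
\end{corollary}

\begin{proof}
Every nonzero distance lies between $n^{-O(1)}$ and $n^{O(1)}$. For $\FD$, this follows from the critical values of Alt and Godau~\cite{AG}: each is the distance from a vertex to a vertex or an edge, or is at least half the distance between two distinct vertices.

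Apply Theorem~\ref{thm:main} with parameter $\eps/2$, increasing $c$ accordingly, for $O(\log n)$ consecutive powers of two $\delta$. The largest exceeds every distance. The smallest, $\delta_0$, has $\alpha\delta_0$ below every nonzero distance. The oracle finds the least $\delta$ at which the two chains share a label. It reports $0$ if $\delta=\delta_0$, and $\alpha\delta$ otherwise. The answer is at least the true distance and at most $2\alpha$ times it.

For each $\delta$ and each label, join the chains carrying that label by a star. Give its edges weight $\alpha\delta$, or $0$ if $\delta=\delta_0$. Edge weights are upper bounds on distances, and every pair is joined by at most two edges of total weight at most $4\alpha$ times its distance. The lightest edge and a minimum spanning tree of this graph give the last item.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that a collection of arbitrary chains can be fingerprinted and searched in near-linear time, at the price of a polylogarithmic factor in the Fr\'echet distance. Three limitations remain.

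First, the exponent of the logarithm grows as $1/\eps$, because each dictionary uses up a polylogarithmic factor of the range $G_h$. We do not obtain a polylogarithmic ratio in $n\operatorname{polylog}n$ time. For a single pair and fixed $\eps$, the constant ratio of Huang, Wang, and Zhang~\cite{HWZ} is better than ours.

Second, we answer the question raised by Colombe and Fox only for families of subcurves that are given in advance, in time near-linear in their total length. We do not know how to support all subcurves of a chain after near-linear preprocessing.

Third, our bounds for the continuous distance assume polynomial spread. It would be good to remove this assumption.

\end{document}
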